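\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{Meromorphic groups in families.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Fact}[Theorem]{Fact}
\newenvironment{proof}{\medbreak\noindent{\bf Proof:}}{\hspace{\fill}$\dashv$\bigbreak}
\newcommand{\A}{{\mathcal A}}
\newcommand{\KC}{{\mathcal C}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Ga}{{\mathbb G}_a}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\ii}{\sqrt{-1}\,}
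\newcommand{\Ball}{{\mathbf B}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\maketitle

\begin{abstract}
We classify the connected groups definable in elementary extensions of the structure of compact complex spaces. Such a group is known to be an extension of a compact group by a linear algebraic group. We determine exactly which compact groups occur, in terms of unpolarized variations of Hodge structure, and which extensions occur. We show that the Pillay--Scanlon conjecture on definability in the K\"ahler reduct holds for a group if and only if its variation has a real polarization. As a consequence we disprove the conjecture that the theory of compact K\"ahler manifolds is nonmultidimensional.
\end{abstract}

\section{Introduction}

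Let $\A$ be the many-sorted structure of irreducible compact complex spaces, with the analytic subsets of products as relations. Let $\KC$ be its reduct to the spaces bimeromorphic to K\"ahler manifolds. We write $\A'$ for a saturated elementary extension of $\A$, and $\KC'$, $\C'$ for the corresponding extensions of $\KC$ and of the complex field. The groups definable in $\A$ are the meromorphic groups. Those definable in $\A'$ are the generic members of families of meromorphic groups over a compact base.

Pillay and Scanlon \cite{PS}, extending work of Fujiki \cite{Fu}, proved that a connected meromorphic group is an extension of a complex torus by a linear algebraic group, and so is definable in $\KC$. They conjectured that every group in $\A'$ is likewise definably isomorphic to a group in $\KC'$ (\cite{PS}, Conjecture 5.3). Aschenbrenner, Moosa and Scanlon \cite{AMS} then characterised the strongly minimal groups in $\A'$. Scanlon \cite{Sc} showed that every group in $\A'$ is an extension of a definably compact group by a linear algebraic group.

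In the standard model such a theorem names the factors completely, since every complex torus is a sort. In $\A'$ it does not: a holomorphic family of tori over a Zariski open set need not have a compactification on which the group law is meromorphic. It remains to say which compact groups exist, what their homomorphisms and extensions are, and which of the resulting groups lie in $\KC'$. The conjecture cannot hold as stated, because of families going back to Lieberman (see \cite{DOP} and Remark \ref{examples}); we claim no novelty for that observation.

By a \emph{variation} we mean an integral variation of Hodge structure $\V$ of type $(-1,0),(0,-1)$, with no polarization. It is the same thing as a holomorphic family of complex tori $J(\V)$ with a zero section. We call $\V$ \emph{admissible} if, after a generically finite base change, it has limit mixed Hodge structures, its monodromy cones are uniformly nondegenerate, and its vanishing cycles are constant along the boundary. The exact conditions are in Definition \ref{ss}. Our results are the following.

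\begin{Theorem}\label{T1}
Let $\V$ be a variation on a dense Zariski open subset of a compact complex manifold. Then $J(\V)$ is a meromorphic family of groups, after a generically finite base change, if and only if $\V$ is admissible. The meromorphic structure is unique, and all morphisms of admissible variations are meromorphic.
\end{Theorem}

We call the generic fibre $T$ of such a family a \emph{nonstandard torus}. The dual of an admissible variation is admissible, so $T$ has a definable dual $\hat T$.

\begin{Theorem}\label{T2}
Every connected group $G$ definable in $\A'$ lies in a unique definable exact sequence $1\to L\to G\to T\to1$, where $L$ is a connected linear algebraic group over $\C'$ and $T$ is the nonstandard torus of an admissible variation. Every such pair $L,T$ occurs. If the centre of $L$ has character group $\Xi$ and unipotent part $\Ga^n$, then the definable extensions of $T$ by $L$ are classified by
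\[ \Hom(\Xi,\hat T)\times(\Lie\hat T)^n. \]
\end{Theorem}

\begin{Theorem}\label{T3}
The group $G$ is definably isomorphic to a group in $\KC'$ if and only if the variation of $T$ has a real polarization. Every variation with a real polarization is admissible. Its torus is isogenous to the product of an abelian variety over $\C'$ and the generic fibre of a smooth K\"ahler family of tori over a projective manifold.
\end{Theorem}

When the base is a point, Theorems \ref{T2} and \ref{T3} give back the structure theorem of \cite{PS}, which we use fibre by fibre. The second factor in Theorem \ref{T3} can vary even when it has no subvarieties.

\begin{Theorem}\label{T4}
There is a compact K\"ahler fivefold with a submersion onto a curve such that the very general fibre is a strongly minimal nonalgebraic torus, and two very general fibres admit no correspondence. Hence $Th(\KC)$ is multidimensional. There is no such family of tori with fibres of dimension less than $4$.
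\end{Theorem}

This disproves Conjecture II of Moosa and Pillay \cite{MP}, a problem also discussed by Campana \cite{Ca}. It does not affect Campana's recent isotriviality conjecture \cite{Ca26}, in which the base has algebraic dimension zero.

The exact sequence in Theorem \ref{T2} is Scanlon's; we include a short proof, as we need it in a specific form. Our local conditions on $\V$ are close to those in the theory of log complex tori of Kajiwara, Kato and Nakayama \cite{KKN}. As there, the local models come from Mumford's construction \cite{Mu}. What we add is that an arbitrary, possibly non-K\"ahler, compactification forces these conditions, that it forces a further global one, and that together they suffice globally. The use of o-minimality for periods follows the approach of \cite{PeS} and \cite{BKT}. The extension formula is the analogue in $\A'$ of the Weil--Barsotti formula. Smooth K\"ahler families of tori are studied in \cite{Cl}, and families of meromorphic groups acting on K\"ahler fibrations in \cite{CKS}.

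Section 2 fixes notation. In section 3 we bound the real coordinates of a meromorphic family and obtain the exact sequence. Sections 4 and 5 prove the two directions of Theorem \ref{T1}. Theorems \ref{T2} and \ref{T3} are proved in sections 6 and 7, and Theorem \ref{T4} in section 8.

\section{Preliminaries}

A \emph{base} is a connected compact complex manifold $B$, and $U$ always denotes a dense Zariski open subset of it. A \emph{base change} is a surjective holomorphic map of bases. It is an \emph{alteration} if it is generically finite. Finite unramified covers of $U$ extend to alterations.

Any tuple from $\A'$ is interdefinable with a generic point of a base, and adding parameters is a base change. A first order property holds of a generic fibre if and only if it holds of all fibres over some $U$, so we often shrink $U$ without comment. Both $\A$ and $\KC$ eliminate imaginaries. The reduct $\KC'$ is stably embedded, and $\C'$ is a stably embedded pure field. The generic fibre of a coherent sheaf on $B$ is a definable vector space over $\C'$.

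\begin{Definition}
A meromorphic family of groups over $B$ is a submersion $\G\to U$ with a holomorphic fibrewise group structure and connected fibres $G_s$, together with a finite atlas of $\G$ by Zariski open subsets of compact spaces. We require the transition maps, the projection, the identity section and the group operations to be meromorphic in these charts.
\end{Definition}

A \emph{model} of $\G$ is a compact manifold $\pi:Y\to B$ with a divisor $E$ and a proper modification $\mu:Y\setminus E\to\G$ which is meromorphic in the charts. To obtain one, take a manifold dominating the compactifications of all the charts, and take the union of the preimages of the charts. After shrinking $U$, we may assume that $Y_U\to U$ is smooth and that $\mu$ is a modification on each fibre. If the $G_s$ are compact, then $Y\setminus E=Y_U$.

\begin{Fact}\label{weil}
(i) {\rm(\cite{PS})} A connected meromorphic group is meromorphically an extension of a complex torus by a connected linear algebraic group, and has a compactification in $\KC$.

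(ii) {\rm(Weil's construction with parameters; see \cite{AMS}.)} Every connected group definable in $\A'$ is definably isomorphic to the generic fibre of a meromorphic family. For a group in $\KC'$ the charts can be taken in $\KC$. Definable homomorphisms come, after base change, from meromorphic homomorphisms of families.
\end{Fact}

A variation on $U$ is a local system $\V$ of lattices $V$ of rank $2g$, with a holomorphic subbundle $F\subset\V\otimes\OO$ such that $V_\C=F_s\oplus\bar F_s$. The family $J=J(\V)$ has fibres $V_\C/(F_s+V)$. The dual variation is $(\V^*,F^\perp)$, with family $\hat J$. Over a simply connected set $C\subset U$ we have $J_C=C\times V_\R/V$. We call this the \emph{real trivialization}.

We say \emph{tame} for ``definable in the o-minimal structure $\R_{\rm an,exp}$'', keeping ``definable'' for $\A$ and $\A'$. Compact complex spaces, their Zariski open subsets and meromorphic maps are globally subanalytic, hence tame. A map to or from $J$ is tame if it is so in the real trivializations over a finite subanalytic partition of $U$. We use cell decomposition, definable choice and Hardt triviality freely \cite{DM}.

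\begin{Fact}\label{omin}
(i) {\rm(\cite{CM})} If $f(x,\theta)$ is globally subanalytic and integrable in $\theta$ for each $x$, then $\int f(x,\theta)\,d\theta$ is tame.

(ii) {\rm(Bishop's theorem; see \cite{PeS}.)} Let $E$ be an analytic subset of a complex space $M$. If a closed analytic subset of $M\setminus E$ is tame locally on $M$, then its closure is analytic. In particular a tame holomorphic map between Zariski open subsets of compact spaces is meromorphic.
\end{Fact}

\begin{Fact}\label{mono}
{\rm(Monodromy theorem.)} Let a complex manifold map properly to a disc, smoothly over the punctured disc. Then the monodromy $\gamma$ on $H^1$ of the fibre satisfies $(\gamma^m-1)^2=0$ for some $m\geq1$.
\end{Fact}

No K\"ahler hypothesis is needed here. After resolution, a power of $\gamma$ acts trivially on the sheaves of nearby cycles, and their spectral sequence filters $H^1$ in two steps.

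We say that $\V$ has \emph{level $3$} if $\V/3\V$ is constant. This can be arranged by an alteration. Quasi-unipotent monodromy operators are then unipotent, and a sub-local system with finite monodromy is constant.

\section{Composition series}

The next lemma is where the meromorphic group law is used.

\begin{Lemma}\label{tame}
Let $\G$ be a meromorphic family, and let $L_s$ be the linear part of $G_s$. After shrinking $U$ there are a variation $\V$ and a surjective holomorphic homomorphism $\alpha:\G\to J(\V)$ with fibrewise kernel $L_s$. The map $\alpha$ is tame, and so is $s\mapsto F_s$ on simply connected subanalytic sets.
\end{Lemma}

\begin{proof}
Take a model $Y$. By Fact \ref{weil}(i), $Y_s$ is in $\KC$ and maps onto $G_s/L_s$ with rational general fibres. So $G_s/L_s$ is its Albanese torus. Thus $H_1(Y_s,\Z)/{\rm torsion}$ and $\pi_*\Omega^1_{Y/B}$ define a variation $\V$. Integration along paths in the fibres gives a holomorphic map $Y_U\times_UY_U\to J$, which descends along $\mu$. Taking one endpoint to be the identity gives $\alpha$.

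Partition $U$ into finitely many contractible subanalytic sets $C$ with two properties. First, $g$ sections of $\pi_*\Omega^1_{Y/B}$, holomorphic near $\bar C$, form a basis at every point of $C$. Second, there is a subanalytic trivialization $Y_C\cong C\times Y_{s_0}$. Triangulate $Y_{s_0}$, and join a fixed vertex to each point by one of finitely many edge paths followed by a segment in a simplex. Transport these paths to the other fibres.

By Fact \ref{omin}(i), the integrals of our $g$ forms along these paths, and along loops generating $V$, are tame. So $F_s$ is tame, and we obtain a tame map $Y_C\to V_\R$ which lifts an Albanese map and is bounded on each fibre. Compose it with a subanalytic section of $\mu$ and subtract the value at the identity. The result is a tame lift $\beta:\G_C\to V_\R$ of $\alpha$, with $m_s=\sup_{G_s}|\beta|<\infty$.

The function $\beta(x^2)-2\beta(x)$ is tame with values in $V$. So it takes finitely many values, of norm at most $R$ say. Hence $2m_s\leq m_s+R$, and $|\beta|\leq R$ on all of $\G_C$. A bounded tame map to $V_\R$ gives a tame map to $V_\R/V$.
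\end{proof}

\begin{Remark}\label{bounded}
Let $f$ be a continuous tame map from a simply connected tame set to $J$. Then every continuous lift $\beta$ of $f$ to $V_\R$ is tame and bounded. Indeed, on each of finitely many connected pieces it differs by a constant from a bounded tame lift.
\end{Remark}

\begin{Corollary}\label{rigid}
If $J(\V_1)$ and $J(\V_2)$ are meromorphic families, then every morphism $\V_1\to\V_2$ is meromorphic. In particular a family of tori has at most one meromorphic structure.
\end{Corollary}

\begin{proof}
The morphism is constant in the real trivializations, so it is tame in the charts by Lemma \ref{tame}. Apply Fact \ref{omin}(ii).
\end{proof}

\begin{Proposition}\label{chev}
A connected group $G$ definable in $\A'$ has a unique connected linear normal definable subgroup $L$ such that $G/L$ is the generic fibre of a meromorphic family of tori.
\end{Proposition}

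\begin{proof}
Let $G$ be the generic fibre of $\G$. The kernel $\mathcal L$ of $\alpha$ is tame and analytic, so it is Zariski closed in every chart. Its generic fibre $L$ is a connected normal definable subgroup. By Fact \ref{weil}(ii), $G/L$ is the generic fibre of a meromorphic family, whose fibres are the tori $G_s/L_s$.

Let $(Y,E)$ be a model of $\mathcal L$. The regular functions on $L_s$ separate points, and are sections of the sheaves $\OO(mE)|_{Y_s}$. So for very general $s$, the fibre of some $\pi_*\OO(mE)$ separates the points of $L_s$. For fixed $m$ this is a definable condition on $s$, so one $m$ works over a Zariski open set. Thus $L$ embeds definably in a vector space over $\C'$, and is an algebraic group.

A nontrivial abelian quotient of $L$ would specialize to one of $L_s$. Hence $L$ is linear. By specialization again, definable homomorphisms from a connected linear group to $G/L$ are trivial, which gives uniqueness.
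\end{proof}

\section{Degenerations}

Let $D=\bigcup D_i$ be a simple normal crossing divisor on $B$, and let $\V$ be a variation on $U=B\setminus D$. At $p\in B$ take a small polydisc with coordinates $s=(t_1,\dots,t_k,t')$, in which $D=\{t_1\cdots t_k=0\}$. Put $e(x)=\exp(2\pi\ii x)$ and $t_i=e(z_i)$.

Let $V$ be the lattice of flat sections on the universal cover of the punctured polydisc. A frame of $\Lie J$ gives projections $\rho_z:V_\C\to\C^g$ with kernel $F$, bijective on $V_\R$. For operators $N_i$ we write $N(z)=\sum z_iN_i$. Kernels and images of the $N_i$ are taken in $V_\R$. We write $a>0$ if all $a_i>0$, and $\Ball$ for a closed unit ball in $V_\R$. A \emph{sector} is a region where the arguments of the boundary coordinates are bounded.

\begin{Definition}\label{ss}
The variation $\V$ is semistable if the following hold at every $p$.
\begin{itemize}
\item[(S0)] The local monodromies are $1+N_i$, with $N_iN_j=0$ for all $i,j$. In a suitable frame $\rho_z=P(s)(1+N(z))$, where $P$ is holomorphic at $p$ and $P(p)$ is surjective.
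\item[(S1)] Put $K=V\cap\bigcap\ker N_i$ and $W=V\cap\sum\im N_i$. Then $P(p)$ maps $K_\R\oplus\ii W_\R$ bijectively to $\C^g$.
\item[(S2)] For $a>0$ the map $N(a):(V/K)_\R\to W_\R$ is invertible, and the operators $a_iN(a)^{-1}N_i$ are bounded independently of $a$.
\item[(S3)] The local system $W_i=V\cap\im N_i$ on $D_i$ is constant.
\end{itemize}
A variation is admissible if it becomes semistable after an alteration.
\end{Definition}

The second half of (S0) says that $F$ extends to a subbundle of Deligne's canonical extension. Thus (S0) is preserved by pullback. Condition (S1) says that $W\subset K\subset V$ and $\ker P(p)$ form a mixed Hodge structure. Over a curve, (S2) and (S3) are automatic.

\begin{Lemma}\label{dual}
The dual of a semistable variation is semistable.
\end{Lemma}

\begin{proof}
The dual data are $-N_i^t$, $\hat K=W^\perp$ and $\hat W=K^\perp$, and $\hat P(s)$ is restriction to $\ker P(s)$. So (S0) holds. Condition (S1) says that $V_\C=\ker P(p)\oplus(K_\R+\ii W_\R)$. Taking annihilators for the imaginary part of the pairing gives (S1) for the dual. Condition (S3) dualizes through the flat isomorphism $N_i:V_\R/\ker N_i\to\im N_i$.

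For (S2), we may restrict to $a_1\geq\dots\geq a_k>0$. Let $r_j$ be the rank of $N_1+\dots+N_j$. By (S2) at nearby points, $r_j$ is both the dimension of $\sum_{i\leq j}\im N_i$ and the codimension of $\bigcap_{i\leq j}\ker N_i$. Take a basis of $W_\R$ adapted to these sums. Let $\delta(a)$ be diagonal, with entry $a_j$ in positions $r_{j-1}+1,\dots,r_j$.

The sets $\sum a_iN_i\Ball$ are uniformly comparable to the images of the unit ball under $\delta(a)$. So $\delta(a)^{-1}N(a)$ is bounded, and (S2) says that its inverse is bounded. That is, (S2) says
\[ |\det N(a)|\geq c\prod_j a_j^{r_j-r_{j-1}} \]
for some $c>0$. This condition is unchanged by transposition.
\end{proof}

In the next two lemmas, $\V$ satisfies (S0) and $J$ is a meromorphic family. We fix a model $\pi:X\to B$, smooth over $U$, with $\mu:X_U\to J$ a modification on each fibre.

An \emph{arc} is a holomorphic map $\gamma$ from a disc $\Delta$ to $B$ with $\gamma^{-1}(D)=\{0\}$. If $\tau=e(\zeta)$ is the coordinate and $a_i$ is the order of $\gamma^*t_i$, then along the arc $\rho=P_\gamma(\tau)(1+\zeta N)$ with $N=N(a)$. Here $P_\gamma$ is holomorphic and surjective at $0$.

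\begin{Lemma}\label{arc}
Along an arc, $\rho^{-1}:\C^g\to V_\R$ is bounded on sectors near $0$. Moreover $P_\gamma(0)$ maps $\ker N\oplus\ii\im N$ bijectively to $\C^g$.
\end{Lemma}

\begin{proof}
Let $Y\to\Delta$ be the pullback of $X$, resolved so that $Y_0$ has normal crossings. Let $\beta$ be the multivalued real lift of $\mu$, and put $\ell=\rho(\beta)$. Then $\ell$ is holomorphic, and its differential along the fibres is a single-valued $\C^g$-valued form $\omega$.

Near a point on just one component of $Y_0$ there are coordinates $(w_1,w')$ with $\tau=w_1^m$. By Remark \ref{bounded}, $\ell=O(|\log\tau|)$ on sectors. By Cauchy's estimate the same bound holds for $\partial\ell/\partial w'$, which is therefore holomorphic. By Hartogs' theorem, $\omega$ extends holomorphically to $Y$ as a section of $\Omega^1_{Y/\Delta}(\log Y_0)^g$.

Let $\xi$ be a linear form on $\C^g$ such that $\xi\omega$ vanishes on the reduced fibre. We show that $\xi=0$. The coefficients of $\xi\omega$ are $O(|\tau|^\epsilon)$ for some $\epsilon>0$. Represent $y\in V$ by a subanalytic family of loops in $Y_\tau$, for real $\tau>0$. Each loop splits into boundedly many pieces, each in a sector of one chart, on which the real and imaginary parts of the logarithmic coordinates are monotone. So its length in a logarithmic metric is $O(|\log\tau|)$. Hence
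\[ \xi P_\gamma(\tau)(y+\zeta Ny)\to0 . \]
Applying this to $Ny$ gives $\xi P_\gamma(0)Ny=0$, and then $\xi P_\gamma(0)y=0$. As $P_\gamma(0)$ is onto, $\xi=0$.

So there are $g$ small discs in the smooth part of the reduced fibre whose tangent vectors are sent by $\omega$ to a basis of $\C^g$. Move them, in the coordinates above, to discs $\delta_j$ in $Y_\tau$. As $\tau\to0$, the map
\[ (x_1,\dots,x_g)\mapsto\sum_j\big(\ell(\delta_j(x_j))-\ell(\delta_j(0))\big) \]
converges to a map with invertible differential at $0$. So its image contains a fixed ball. Its values are images under $\rho$ of bounded vectors, by Remark \ref{bounded}. Thus $\rho^{-1}$ is bounded.

Now suppose $P_\gamma(0)(\kappa+\ii Ny)=0$, with $\kappa\in\ker N$ and $y\in V_\R$. At $\zeta=\ii\lambda$ we have $\rho(\kappa+y/\lambda)=O(1/\lambda)$, so $\kappa=0$. Then $\rho(Ny)\to0$, so $Ny=0$. Bijectivity follows by counting dimensions.
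\end{proof}

Taking $t_i=\tau$ for all $i$ shows that $P(p)$ is injective on $K_\R$, which contains $W_\R$.

\begin{Lemma}\label{local}
Let $\varphi$ be a holomorphic map from a polydisc to $B$, with $\varphi(0)=p$ and $\varphi^{-1}(D)=\{w_1\cdots w_m=0\}$. Let $f$ be a tame holomorphic lift of $\varphi$ to $J$ off this divisor, and let $\beta$ be its real lift. Write $w_j=e(\zeta_j)$, $u=\Ima\zeta$, and $z=M\zeta+(\text{holomorphic})$ with $M$ an integer matrix. Then there are $c_j\in V\cap\im N(Me_j)$ and a holomorphic $h$ such that, with $c(\zeta)=\sum\zeta_jc_j$,
\begin{equation}\label{form}
\rho_z(\beta)=h+P(s)c(\zeta),\qquad N(Mu)\beta=c(u)+O(1).
\end{equation}
The second estimate holds on sectors near $0$.
\end{Lemma}

\begin{proof}
Put $\ell=\rho_z(\beta)$, and define $c_j\in V$ by $\ell(\zeta+e_j)=\ell(\zeta)+\rho_z(c_j)$. Restrict to a disc transverse to $\{w_j=0\}$, and drop the index $j$. The function
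\[ \ell-P_\gamma(\tau)\Big(\zeta c+\tfrac{\zeta(\zeta-1)}2Nc\Big) \]
is single-valued of logarithmic growth, so it is holomorphic. But $\ell=P_\gamma(\tau)(\beta+\zeta N\beta)$ with $\beta$ bounded. The term in $\zeta^2$ gives $P_\gamma(0)Nc=0$, so $Nc=0$ by Lemma \ref{arc}. The term in $\zeta$ then gives $P_\gamma(0)(c-N\beta)\to0$, so $N\beta\to c$. Thus $c_j\in\im N(Me_j)$.

In particular every $N_i$ kills $c_j$. So $h=\ell-P(s)c(\zeta)$ is single-valued of logarithmic growth, hence holomorphic. On a sector this gives $P(s)(N(Mu)\beta-c(u))=O(1)$. The vector in brackets lies in $W_\R$, on which $P(p)$ is injective.
\end{proof}

\begin{Proposition}\label{nec}
If $J(\V)$ is a meromorphic family, then $\V$ is admissible.
\end{Proposition}

\begin{proof}
\emph{Step 1.} Condition (S0).

Shrink $U$ so that a model as above exists, and alter $B$ so that $D$ has simple normal crossings and $\V$ has level $3$. By Fact \ref{mono} the local monodromies are unipotent, and their logarithms satisfy $N(a)^2=0$ for all $a\in\Z^k_{\geq0}$. So $N_iN_j=0$.

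The map $(1+N(z))F$ to the Grassmannian is single-valued, and is tame by Lemma \ref{tame}. So $F$ is a meromorphic section of the Grassmann bundle of Deligne's extension. After a modification of $B$ which is an isomorphism over $U$, (S0) holds.

Arrange that $\pi^{-1}(D)=\bigcup E_j$ has simple normal crossings. Let $M$ be the matrix of multiplicities of the $E_j$ in the $\pi^*D_i$.

\medskip\noindent
\emph{Step 2.} Polyhedral bounds.

Fix $p\in D$. Cover a neighbourhood of $X_p$ by finitely many small charts centred on $X_p$, and apply Lemma \ref{local} to $\mu$ on each. A chart gives a closed cone $\{(Mu,c(u)):u\geq0\}$ in $\R^k\times W_\R$. A vector $y\in V$ translates cones by $(a,v)\mapsto(a,v+N(a)y)$. Write $C(a)$ for the fibre of a cone $C$ over $a$. We claim that for finitely many translates $C$ of these cones, and some $R$,
\begin{equation}\label{cones}
N(a)\Ball\ \subset\ \bigcup_C C(a)\ \subset\ R\,N(a)\Ball\qquad\text{for all }a\geq0.
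\end{equation}
The second inclusion follows from (\ref{form}), by scaling $u$ to infinity with $\beta$ bounded.

For the first, let $a>0$ and $y\in\Ball$. Choose points of $X$ over $z=\ii\lambda a$, $t'=0$, with real coordinate $y$, and let $\lambda\to\infty$. A subsequence lies in one of our charts, which we cover by a fixed sector. There $\beta=(1+N(n))(y+y')$, where $n$ is a bounded integer vector and $y'\in V$. Since $\beta$ is bounded on the sector, $y'$ lies in a finite set independent of $a$, $y$ and $\lambda$.

Dividing (\ref{form}) by $\lambda$, we find that $(a,N(a)(y+y'))$ lies in the cone of the chart. This proves the first inclusion for $a>0$. The case $a\geq0$ follows by taking limits.

\medskip\noindent
\emph{Step 3.} The kernels.

Choose a regular subdivision of the orthant indexed by all the $D_i$, such that every cone generated by some columns of $M$ is a union of cones of the subdivision. It defines a toroidal modification $B'\to B$, which is an isomorphism over $U$. A point $p'\in B'$ over $p$ corresponds to a cone $\sigma$ whose relative interior lies in $\R^k_{>0}$. If $\sigma$ has generators $a^{(i)}$, then the monodromy logarithms at $p'$ are $N_i'=N(a^{(i)})$.

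\medskip\noindent
\emph{Claim.} If $a$ is an integer point in the relative interior of $\sigma$, then $\ker N(a)=\bigcap\ker N'_i$.

Let $y\in V\cap\ker N(a)$, and take an arc $\gamma$ through $p$ with orders $a$. By Lemma \ref{arc}, the exponential map $\Delta^*\times\C^g\to J$ is tame on bounded sets near $\tau=0$. By Fact \ref{omin}(ii), composing it with $\mu^{-1}$ gives a meromorphic map $\phi$ from $\Delta\times\C^g$ to $X$. This map is invariant under $(\tau,v)\mapsto(\tau,v+P_\gamma(\tau)y)$.

Where $\phi$ is holomorphic, $\phi^*E_j=u_j\{\tau=0\}$ for constants $u_j\geq0$ with $Mu=a$. The indeterminacy locus meets $\{0\}\times\C^g$ in a proper analytic subset. So we can join some $(0,v)$ to $(0,v+P_\gamma(0)y)$ by a path in $\{0\}\times\C^g$ avoiding it. The image of this path is a loop over $p$, lying in those $E_j$ with $u_j>0$ and missing the others.

Moving the path to a small $\tau\neq0$ gives a loop of class $y$ in a fibre, lying in a punctured tubular neighbourhood of this stratum. There it commutes with the meridians of the $E_j$ with $u_j>0$. In the fundamental group $V\rtimes\Z^k$ of $J$ over the punctured polydisc, this says that $N(Me_j)y=0$ for these $j$. The cone generated by these $Me_j$ contains $a$, so it contains $\sigma$. Hence $N_i'y=0$ for all $i$. The reverse inclusion is clear, and the claim is proved.

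\medskip\noindent
\emph{Step 4.} Conditions (S1) and (S2) on $B'$.

If a cone $C$ in (\ref{cones}) has a point over the relative interior of $\sigma$, then its projection contains $\sigma$. Let $a$ tend to $a^{(i)}$ from within that interior. We see that the fibres $C(a^{(i)})$ of such cones cover $N'_i\Ball$. So for one of them, $C(a^{(i)})$ has nonempty interior in $\im N'_i$.

For $a=\sum\lambda_la^{(l)}$ with all $\lambda_l>0$, convexity gives $C(a)\supset\sum\lambda_lC(a^{(l)})$. Therefore
\[ \lambda_i\big(C(a^{(i)})-C(a^{(i)})\big)\subset C(a)-C(a)\subset2R\,N(a)\Ball . \]
So $\lambda_iN'_i\Ball\subset R'N(a)\Ball$ for a constant $R'$. In particular $\im N(a)=\sum\im N_i'$. By the Claim, the dimension of this space is the codimension of $\bigcap\ker N_i'$. This proves (S2) at $p'$. Condition (S1) is now Lemma \ref{arc}, applied on $B'$ to the arc through $p'$ on which all boundary coordinates equal $\tau$.

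\medskip\noindent
\emph{Step 5.} Condition (S3).

Replace $B$ by $B'$ and choose a new model. Apply Step 2 at a general point $p$ of $D_i$, where $k=1$. Let $m_j$ be the multiplicity of $E_j$ in $\pi^*D_i$. Each $C(1)$ is a translate of the convex hull of some $c_j/m_j$. So by (\ref{cones}), $\im N_i$ is spanned by the vectors $m_{j'}c_j-m_jc_{j'}$ attached to the points of $E_j\cap E_{j'}\cap X_p$.

Changing $\beta$ by $y\in V$ changes $c_j$ by $m_jN_iy$. So these vectors do not depend on the lift, and they are locally constant on $E_j\cap E_{j'}$. Over a dense Zariski open subset of $D_i$, each $E_j\cap E_{j'}$ is empty or a proper submersion. The vectors therefore form a finite spanning set which the monodromy along $D_i$ permutes. So $W_i$ has finite monodromy, and by level $3$ it is constant.
\end{proof}

\section{Compactifications}

\begin{Proposition}\label{suff}
If $\V$ is semistable, then $J$ is a meromorphic family. More precisely, $J=X_U$ for a compact normal space $X\to B$ on which the group operations are meromorphic.
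\end{Proposition}

\begin{proof}
\emph{Step 1.} A compatible system of fans.

Let $S$ be a connected stratum of $(B,D)$, lying on the $D_i$ with $i\in I$. By (S3) and (S2), the lattices $W_S=W$ and $\Lambda_S=V/K$, and the maps $N_i$ between them, are constant along $S$. Put
\[ \Omega_S=\{(a,N(a)y):a\in\R^I_{\geq0},\ y\in V_\R\}. \]
The group $\Lambda_S$ acts on $\Omega_S$ by $(a,v)+y=(a,v+N(a)y)$. The part of $\Omega_S$ over the face $I'\subset I$ is canonically $\Omega_{S'}$, for the adjacent stratum $S'$. The action there is through $\Lambda_S\to\Lambda_{S'}$.

For each $i$ choose a rational polytope $Q_i$ which is a neighbourhood of $0$ in $W_{i,\R}$. Put $C_S=\{(a,v):a\geq0,\ v\in\sum a_iQ_i\}$. These rational cones are compatible with faces. If the $Q_i$ are large, then the translates of $C_S$ cover $\Omega_S$ for every $S$. By (S2), $N(a)^{-1}C_S(a)$ is bounded uniformly for $a>0$. So only finitely many translates meet $C_S$ over $a>0$; call them its neighbours.

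By descending induction on $|I|$, choose finite sets $H_S$ of rational linear forms on $\R^I\times W_{S,\R}$. We require $H_S$ to contain the $a_i$, forms defining $C_S$ and its neighbours, and the restrictions of the forms chosen for deeper adjacent strata.

Let $x\in\Omega_S$ lie over $a>0$. Its \emph{cell} is the set of $x'$ such that $x'-y$ and $x-y$ have the same signs under $H_S$, for every $y$ with $x\in C_S+y$. All points of the cell lie in the same translates of $C_S$. So the cells partition this part of $\Omega_S$, invariantly, into relatively open rational convex cones. Over the other faces we use the cells of the adjacent strata. The cone $C_S$ is a union of finitely many cells.

Suppose $x''$ lies in the closure of the cell of $x$. Then $x''$ lies in every translate containing $x$, and its own cell is defined by at least the same forms. So its cell lies in that closure. Thus the boundary of a cell is a finite union of cells of smaller dimension.

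Choose a rational ray in each nonzero cell, equivariantly. This is possible because $\Lambda_S$ acts freely on the cells over $a>0$. By induction on dimension, subdivide each cell by joining its ray to its already subdivided boundary. We obtain $\Lambda_S$-invariant rational simplicial fans $\Sigma_S$ with support $\Omega_S$, compatible with faces. Each of their cones lies in a translate of $C_S$, and $C_S$ is a finite union of their cones.

\medskip\noindent
\emph{Step 2.} The local models.

Let $p\in S$, and let $\Delta$ be a small polydisc about $p$, on which the map in (S1) remains bijective. Put $\mathcal S=(\Delta\times\C^g)/P(K)$. By (S1), $\mathcal S$ is a principal bundle, with group $\mathbb T=W_\C/W$, over a proper family of complex tori on $\Delta$. Over $U$ we have $J=\mathcal S/\Lambda_S$. Here $y$ acts by translation by the holomorphic section $P(s)y$, followed by the element $N(z)y$ of $\mathbb T$.

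Let $Z\to\C^I$ be the toric variety of $\Sigma_S$, which is locally of finite type. Put
\[ \tilde X=(\mathcal S\times_{\C^I}Z)/\mathbb T . \]
This is a normal Hausdorff space in which $\mathcal S_U$ is dense. Since $\Sigma_S$ is invariant, the action of $\Lambda_S$ extends to $\tilde X$.

Write a point of $\mathcal S_U$ as $P(s)(\kappa+\ii v)$, with $\kappa\in K_\R$ and $v\in W_\R$, and put $a=\Ima z$. Consider a subset of $\mathcal S_U$ lying over a compact subset of $\Delta$. By the definition of the affine toric charts, it is relatively compact in $\tilde X$ if and only if its pairs $(a,v)$ stay within bounded distance of finitely many cones of $\Sigma_S$. By Step 1 and (S2), this holds if and only if $N(a)^{-1}v$ is bounded.

Let $\bar\beta\in\Lambda_{S,\R}$ be the class of the real coordinate of the point. From $\rho_z=P(s)(1+N(z))$ we get $v=(N(a)+R_s)\bar\beta$, where $R_s$ is a bounded linear map. By (S2), $\|N(a)^{-1}\|=O(1/\min a_i)$. So for $\Delta$ small, $\|N(a)^{-1}R_s\|\leq\frac12$. We conclude:
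\begin{quote}
a subset of $\mathcal S_U$ over a compact subset of $\Delta$ is relatively compact in $\tilde X$ if and only if $\bar\beta$ is bounded on it.
\end{quote}
Now $y\in\Lambda_S$ translates $\bar\beta$ by $y$, and $\mathcal S_U$ is dense. It follows that $\Lambda_S$ acts properly discontinuously, hence freely, and that $\tilde X/\Lambda_S$ is proper over $\Delta$.

\medskip\noindent
\emph{Step 3.} Gluing.

The model does not depend on the frame. It does not depend on the $t_i$ either, since $(\C^*)^I$ acts on $Z$.

Let $p'\in\Delta$ lie in the stratum $S'$, with lattices $K'\supset K$ and $W'\subset W$. Near $p'$ only the cones of $\Sigma_{S'}$ contribute to $\tilde X$. So there $\tilde X$ is obtained from $\mathcal S$ by using the subtorus $W'_\C/W'$ and the toric variety of $\Sigma_{S'}$. The group $K'/K$ acts near $p'$ by holomorphic sections of $\mathcal S$, and $\mathcal S/(K'/K)$ is the family $\mathcal S'$ attached to $p'$. Hence $\tilde X/(K'/K)$ is the space $\tilde X'$ attached to $p'$.

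Thus the identity of $J$ extends to isomorphisms of the local models on overlaps. They glue to a compact space $X$ with $X_U=J$.

On a relatively compact chart of $\tilde X$, cut into sectors, the real coordinate $\beta$ is a tame function of the chart coordinates, through their logarithms. Its class $\bar\beta$ is bounded by Step 2. We can take $\kappa$ bounded, and then $\beta$ is bounded. So the real trivializations are tame on $X$. The zero section, addition and inversion are therefore tame, and so meromorphic by Fact \ref{omin}(ii).
\end{proof}

Propositions \ref{nec} and \ref{suff} and Corollary \ref{rigid} prove Theorem \ref{T1}.

\section{Extensions}

Let $T$ be a nonstandard torus. We may assume that its variation is semistable. By Lemma \ref{dual} and Proposition \ref{suff}, both $J$ and $\hat J$ have compactifications $X$ and $\hat X$.

Recall that the Poincar\'e bundle $\PP$ on $J\times_U\hat J$ consists of triples $[x,\chi,w]\in V_\C\times V_\C^*\times\C$. Here $x$ is taken modulo $F$ and $\chi$ modulo $V^*$, and
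\[ [x,\chi,w]=[x+y,\chi,e(\chi(y))w]=[x,\chi+\xi,e(\xi(x))w] \]
for $y\in V$ and $\xi\in F^\perp$. It has the metric
\[ \|[x,\chi,w]\|=|w|\exp(2\pi\Ima\chi(\beta)), \]
where $\beta$ is the real vector congruent to $x$ modulo $F$. For fixed $\chi$, adding the $x$'s and multiplying the $w$'s makes $\PP^\times$ an extension of $J_s$ by $\Gm$. Classically, this identifies $\hat J_s$ with ${\rm Pic}^0(J_s)$ and with the group of such extensions. Commutative extensions by $\Ga$ are classified by $\Lie\hat J_s=H^1(J_s,\OO)$.

\begin{Lemma}\label{poinc}
Let $Y$ be a model of $J\times_U\hat J$ with $Y_U=J\times_U\hat J$ and normal crossing boundary. Then $\PP$ extends to a line bundle on $Y$, and $\PP^\times\to\hat J$ is a meromorphic family of groups.
\end{Lemma}

\begin{proof}
On a chart of $Y$ apply Lemma \ref{local} to both projections. We obtain $\beta$ and $c_j$ for the first, and $\hat h$ and $\hat c_j$ for the second. Here $\hat c_j=\hat y_j\circ N(Me_j)$ for some $\hat y_j\in V_\R^*$.

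By (S1), $W_\C\cap\ker P(s)=0$. So the linear form $\hat h$ on $\ker P(s)$ extends holomorphically to a form $\chi_0$ on $V_\C$ which vanishes on $W$. Then $\chi=\chi_0+\hat c(\zeta)$ vanishes on $W$ and represents the second projection.

Consider the holomorphic frame $\varepsilon=[\beta,\chi,1]$. A turn around $w_j=0$ replaces it by $[\beta+c_j,\chi+\hat c_j,1]$. This equals $\varepsilon$, because $\chi(c_j)=0$. So $\varepsilon$ is single-valued, and
\[ \log\|\varepsilon\|=2\pi\,\hat c(u)(\beta)+O(1). \]
Near a general point of $\{w_j=0\}$, (\ref{form}) gives $u_jN(Me_j)\beta=u_jc_j+O(1)$. Hence there $\log\|\varepsilon\|=-\hat y_j(c_j)\log|w_j|+O(1)$.

So the sections of $\PP$ which are bounded near the general points of the boundary components form an invertible sheaf on $Y$. On the whole chart, the norm of a frame of this sheaf is bounded above and below by powers of $|w_1\cdots w_m|$. The identity section, multiplication and inversion of $\PP^\times$ are compatible with the metric. So they have polynomial growth in such frames, and are meromorphic.
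\end{proof}

We write $\Ext$ for definable commutative extensions, allowing any parameters.

\begin{Proposition}\label{ext}
$\Ext(T,\Gm)=\hat T$ and $\Ext(T,\Ga)=\Lie\hat T$.
\end{Proposition}

\begin{proof}
Lemma \ref{poinc} gives a definable extension by $\Gm$ for each point of $\hat T$. The section $x\mapsto[x,0,1]$ has norm $1$, so it is meromorphic. For $\xi\in\Lie\hat T$, consider the tangent vectors to $\PP^\times$ along this section which project to $(0,\xi)$. With the differential of the group law, they form a definable extension of $T$ by $\Ga$ of class $\xi$.

It remains to show that the fibrewise class of any definable extension is meromorphic, and that the extension splits definably if this class is zero.

Change base so that the extension comes from a meromorphic family $\G\to J$. Take a model $(Y,E)$ of $\G$ with a holomorphic map $q:Y\to X$. Let $\partial$ be the meromorphic vector field generating the action of $\Gm$ or $\Ga$. Let $\mathcal E\subset q_*\OO(mE)$ be the kernel of $\partial-1$ in the first case, and of $\partial^2$ in the second. These operators are $\OO_X$-linear with values in a coherent sheaf, so $\mathcal E$ is coherent.

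Since the action is meromorphic, a holomorphic function over an open subset of $J$ which is linear (respectively affine) on the fibres of $\G$ is meromorphic on $Y$. The largest pole order of such functions along a component of $E$ is locally constant, hence constant. So for large $m$, $\mathcal E|_J$ is the bundle of all such functions.

For $\Gm$, pull $\mathcal E$ back to a model of $J\times_U\hat J$, tensor with the extension of $\PP$, and take the $g$-th direct image on $\hat X$. A bundle in ${\rm Pic}^0(J_s)$ has nonzero $H^g$ only if it is trivial. So over $U$ the support of this coherent sheaf is the graph of the class of $\G$. Hence the class is meromorphic.

For $\Ga$, the sequence $0\to\OO\to\mathcal E\to\OO\to0$ on $J$ extends meromorphically to $X$. Its connecting homomorphism gives a meromorphic section of $R^1\pi_*\OO_X$. The extensions attached to a basis of $\Lie\hat T$ give a meromorphic basis of this sheaf. So again the class is meromorphic.

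Finally, suppose the class is zero. The unique fibrewise homomorphism from $\G$ to $\Gm$ or $\Ga$ which splits the extension is a holomorphic section of $\pi_*\mathcal E$ over $U$. A section of $\mathcal E$ on $J_s$ is determined by its value at $0$. Here that value is the identity function of $\Gm$ or $\Ga$, which is meromorphic in $s$. By Cramer's rule the section is meromorphic.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T2}.}
The exact sequence and the possible $T$ are given by Proposition \ref{chev} and Theorem \ref{T1}.

The adjoint representation is definable, so $G/Z(G)$ is linear. Then $G/(L\cdot Z(G))$ is both linear and a quotient of $T$, so it is trivial. Hence $Z(G)\cap L=Z(L)$, the group $Z(G)$ is a commutative extension of $T$ by $Z(L)$, and
\begin{equation}\label{ros}
G=(L\times Z(G))/Z(L).
\end{equation}
Conversely, this formula turns any commutative extension of $T$ by $Z(L)$ into a connected extension of $T$ by $L$ having it as centre. So the extensions of $T$ by $L$ are classified by $\Ext(T,Z(L))$.

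Now $Z(L)$ is a product of copies of $\Ga$, $\Gm$ and finite cyclic groups $\mu_m$. Since $\Hom(T,\Gm)=0$, the Kummer sequence gives $\Ext(T,\mu_m)=\hat T[m]$. Proposition \ref{ext} finishes the proof. \hspace{\fill}$\dashv$

\section{K\"ahler groups}

A \emph{real polarization} of $\V$ is a flat real alternating form $\omega$ which defines a K\"ahler form on each $J_s$. It need not be rational. A flat nondegenerate form which is a polarization over an open set is one everywhere. Under a base change, the fundamental group maps onto a subgroup of finite index. So, by summing over the sheets of a finite cover, the existence of a polarization is unaffected by base change.

If $U$ is K\"ahler and $\V$ is polarized, then $J$ is K\"ahler (compare \cite{Cl}). Indeed $\omega$ defines a closed form on $J$. It is positive on the fibres, and its kernel is tangent to the holomorphic sections with constant real coordinate. So it is a semipositive $(1,1)$-form, and we can add a K\"ahler form from $U$.

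\begin{Fact}\label{schmid}
{\rm(\cite{Sch}, 4.5 and 7.22; see also \cite{De}.)} Let $\V$ be polarized. Its local monodromies are quasi-unipotent. The Hodge components of a global flat section of a tensor construction on $\V$ are flat.
\end{Fact}

The proofs use the Schwarz lemma and the constancy of bounded plurisubharmonic functions on $U$. They do not require $B$ to be K\"ahler or $\omega$ to be rational. The next lemma is a form of Deligne's semisimplicity theorem. Since $B$ is arbitrary, we include the standard proof, which uses the lattice.

\begin{Lemma}\label{semi}
Let $\V$ be polarized, of level $3$.
\begin{itemize}
\item[(i)] $\V_\C$ is semisimple, and its isotypic components respect the Hodge decomposition.
\item[(ii)] On a unitary isotypic component, the Hodge decomposition is flat.
\item[(iii)] A rational subvariation with no unitary constituent has a rational polarization.
\end{itemize}
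\end{Lemma}

\begin{proof}
(i) The Zariski closure $\mathbf H$ of the monodromy is the stabilizer of a rational line in a tensor space. By level $3$ it acts trivially on this line. So $\mathbf H$ is the group fixing all the flat tensors. By Fact \ref{schmid}, it is normalized by the circle action defining the complex structure of $V_\R$. Since $\mathbf H$ preserves $\omega$, it is stable under transposition for the associated positive form. So it is reductive.

The circle acts on the algebra of flat endomorphisms, and by connectedness it fixes the central idempotents. This gives the second assertion.

(ii) Take the $(0,0)$ part of a flat positive Hermitian form on the component. It is again flat and positive, and makes the two Hodge pieces orthogonal. The form $\ii\omega(x,\bar y)$ is then represented by a flat self-adjoint operator, positive on one piece and negative on the other. So both pieces are flat.

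(iii) A nonzero flat endomorphism of type $(1,-1)$ or $(-1,1)$ has flat image inside $F$ or $\bar F$. On that image $\ii\omega(x,\bar y)$ is definite, so the image is unitary. Hence, in our case, all flat endomorphisms have type $(0,0)$. Therefore all flat alternating forms vanish on $F$. These forms make up a space defined over $\Q$, and a rational one close to $\omega$ is a polarization.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T3}.}
Suppose $G$ is in $\KC'$. Then so is $T$, and it comes from a family with a model $X$ in $\KC$. We can take $X$ to be K\"ahler \cite{Va}. Restrict a K\"ahler form to $X_s$ and push it forward to $J_s$. Its class is flat in $s$, and contains a current dominating a K\"ahler form. Averaging over translations gives a polarization.

Conversely, let $\V$ be any polarized variation. After an alteration, $D$ has normal crossings, $\V$ has level $3$, and the local monodromies are unipotent. Let $\V_1$ be the sum of the isotypic components on which some local monodromy is nontrivial. Let $\V_2$ be the sum of the others. Both are stable under Galois conjugation, so they are rational subvariations. Thus $J$ is isogenous to $J(\V_1)\times_UJ(\V_2)$.

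A unipotent unitary operator is trivial, so $\V_1$ has no unitary constituent. By Lemma \ref{semi}(iii), $J(\V_1)$ is a family of polarized abelian varieties. After adding a level structure, it is pulled back from an algebraic universal family. The classifying map is meromorphic on $B$, by Borel's extension theorem \cite{Bo}.

The local monodromy of $\V_2$ is trivial. So near $D$ its period map is a single-valued map to the bounded realization $\mathfrak H$ of Siegel space. By Riemann's theorem and the maximum principle, it extends across $D$ with values in $\mathfrak H$.

The monodromy group $\Gamma$ of $\V_2$ preserves a lattice and has level $3$, so it is discrete and torsion free. We obtain a holomorphic map $B\to\Gamma\backslash\mathfrak H$. Its image is compact, and the canonical bundle of $\Gamma\backslash\mathfrak H$ is positive, so the image is projective. The tautological family of tori over a resolution of the image is smooth, proper and K\"ahler, and so is its dual.

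Now take the quotient by the finite kernel of the isogeny. After a further alteration, $\V$ is pulled back along a meromorphic map from a variation $\V_0$ over a projective base. Both $J(\V_0)$ and its dual are meromorphic families with models in $\KC$. So $\V$ is admissible by Proposition \ref{nec}. By Corollary \ref{rigid} its torus has the stated form, and $T$ and $\hat T$ are in $\KC'$.

Apply Lemma \ref{poinc} to $\V_0$, after an alteration of its base. The model $Y$ is then in $\KC$. So are the projective completions of $\PP$ and of its tangent bundle. By Proposition \ref{ext}, every commutative extension of $T$ by $\Gm$ or $\Ga$ is in $\KC'$. The group $Z(G)$ embeds in a product of such extensions and $T$. By (\ref{ros}), $G$ is in $\KC'$. \hspace{\fill}$\dashv$

\section{Additional remarks and questions}

The local system below is the classical one on a quaternionic Shimura curve. The new point is to take a generic complex structure on its definite part.

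\medskip\noindent{\bf Proof of Theorem \ref{T4}.}
Let $H$ be the quaternion algebra $(\sqrt2,-1)$ over $\Q(\sqrt2)$. It is a division algebra, and $H\otimes_\Q\R=M_2(\R)\times\mathbb H$. Let $V$ be an order in $H$, and let $\Gamma$ be its group of units of norm one congruent to $1$ modulo $3$. Through the first factor, $\Gamma$ acts freely and cocompactly on the upper half plane.

For $\tau$ in the half plane, let $h_\tau\in SL_2(\R)$ be the complex structure on $\R^2$ induced by $(x,y)\mapsto x-\tau y$. Choose $j\in\mathbb H$ with $j^2=-1$, such that the line $\R j$ contains the second component of no nonzero element of $H$. This excludes only countably many $j$. Give $V_\R$ the complex structure
\[ I_\tau(x_1,x_2)=(h_\tau x_1,\ x_2j). \]
With $\Gamma$ acting on the left, this defines a variation on the compact quotient curve. It is polarized by the area forms on the two columns of $x_1$, suitably signed, together with $\langle x_2j,y_2\rangle$. So $J$ is a compact K\"ahler fivefold, with four-dimensional fibres $T_\tau$.

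For a rational subspace or a rational alternating form on $H$, invariance under $I_\tau$ is a closed analytic condition on $\tau$. So if $\tau$ avoids a countable set, anything of this kind invariant under $I_\tau$ is invariant under all the $I_{\tau'}$. It is then invariant under the elements $(h_{\tau}h_{\tau'}^{-1},1)$, for all $\tau,\tau'$, and these generate $SL_2(\R)\times1$. Galois conjugation exchanges the two simple factors of the norm one group of $H$. So the subspace or form is invariant under that whole group, whose rational points span $H$.

An invariant subspace is therefore a left ideal, so $T_\tau$ is simple. An invariant alternating form is ${\rm Tr}(u\bar xy)$ for some $u\in H$ with $\bar u=-u$. Invariance under right multiplication by $j$ forces $u_2\in\R j$, so $u=0$. Hence $T_\tau$ is not algebraic. A simple nonalgebraic torus has no proper subvarieties of positive dimension (\cite{Ue}, Theorem 10.9). So $T_\tau$ is strongly minimal.

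A correspondence between two such tori is finite over both. Its normalization is unramified over both, by purity of the branch locus, so the tori are isogenous. An isogeny $T_\tau\to T_{\tau'}$ is an element of $GL(V_\Q)$ conjugating $I_\tau$ to $I_{\tau'}$. So for fixed $\tau$ only countably many $\tau'$ occur. Thus the fibres over independent generic points of the curve are orthogonal strongly minimal groups, and $Th(\KC)$ is multidimensional (see \cite{MP}, Remark 5.6).

For the last assertion, take a nonisotrivial K\"ahler family whose very general fibre is a simple nonalgebraic torus of dimension $g$. Its variation is polarized, and we pass to level $3$. By simplicity, the constituents form one Galois orbit. By Lemma \ref{semi} they are neither all unitary nor all nonunitary. So some unitary constituent $S$ has a nonunitary conjugate $S'$.

Each isotypic component carries a flat nondegenerate Hermitian form, so constituents of rank one are unitary. Hence $S$ and $S'$ have rank at least $2$. By Lemma \ref{semi}(ii), $S$ embeds in one of $F,\bar F$, and $\bar S\cong S^*$ embeds in the other. So $\V_\C$ contains $S\oplus S^*$, and therefore also its conjugate $S'\oplus S'^*$. These have no common constituent, so $2g\geq8$. \hspace{\fill}$\dashv$

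\begin{Remark}\label{examples}
\rm Let $\Lambda$ be a local system of lattices with infinite monodromy on a compact curve $C$.

(i) For a fixed elliptic curve $E$, the family $E\otimes\Lambda$ is smooth and proper, so it defines a nonstandard torus. Its complex structure is flat, so a polarization would make the monodromy finite. By Theorem \ref{T3} this torus is not in $\KC'$. Examples of this kind are due to Lieberman.

(ii) Let $\mathcal E\to C_0$ be a semistable elliptic surface with a section and a singular fibre. The variation of $\mathcal E\otimes\Lambda$ on $C_0\times C$ satisfies (S0), (S1) and (S2), and its restriction to every curve not contained in the boundary is admissible. But its vanishing cycles have infinite monodromy along the boundary, and this persists under alterations. So it is not admissible. Thus (S3) cannot be omitted, and definability of a family of groups cannot be tested on curves.
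\end{Remark}

The orthogonal types in Theorem \ref{T4} are modular and nontrivial, and our methods say nothing about trivial types. Is every trivial minimal type in $\KC'$ nonorthogonal to a type over the standard model?

\end{document}
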